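\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.3in]{geometry}
\parskip=\medskipamount

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bd}{\partial}
\newcommand{\cl}{\overline}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\area}{\operatorname{Area}}
\newcommand{\dist}{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title[Closed PMCs without asymptotic hypotheses]{Closed Hypersurfaces of Prescribed Mean Curvature without Asymptotic Hypotheses}
\author{Claude}
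\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper studies which functions $h$ on a non-compact manifold are the mean curvature of a closed hypersurface, assuming nothing at infinity except uniform bounds. An obvious necessary condition is that some bounded domain have boundary mean curvature at most $h$. We show that in $\R^{n+1}$, $3\le n+1\le 7$, this condition is also sufficient outside a nowhere dense set of functions. In a manifold of the same dimension with cocompact isometry group, it is sufficient for almost every constant $h$. Finally, we show that exceptions occur even for periodic data. In every dimension at least three there is a positive periodic function which is not the mean curvature of any closed embedded hypersurface, and there is a periodic metric with no closed embedded hypersurface of mean curvature one.
\end{abstract}

\maketitle

\section{Introduction}

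\subsection{PMC Hypersurfaces in Euclidean Space}
Problem 59 on Yau's list \cite{Y} asks for conditions under which a function on $\R^3$ is the mean curvature of a closed surface of given genus. Mazurowski \cite{Maz} posed the version of the problem in which the topology is left free and $3\le n+1\le 7$:
\begin{itemize}
\item[] Which functions $h\colon\R^{n+1}\to\R$ occur as the mean curvature of a closed, embedded hypersurface?
\end{itemize}
We always compute mean curvature with respect to the outward normal, so that the unit sphere has $H=n$. The boundary of a bounded open set is called an $h$-PMC if it is smooth, almost embedded, and satisfies $H=h$. It is called a $c$-CMC when $h$ is the constant $c$. Here almost embedded means that sheets may touch but may not cross; see Definition \ref{pmcdef}.

The known sufficient conditions restrict the behavior of $h$ far from the origin. Treibergs and Wei \cite{TW} use barriers and a radial monotonicity condition. Caldiroli and Musina \cite{CM} and Mazurowski \cite{Maz} assume that $h$ tends to a constant, that its radial derivative decays, and that the mountain pass level lies below the energy of a sphere at infinity. Stryker \cite{Stryker} developed a min-max theory for functions with a fixed sign outside a compact set. For certain periodic $h$, Goldman and Novaga \cite{GN} solved the equation up to an additive Lagrange multiplier.

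There is also an obvious necessary condition. Call a non-empty, bounded, smooth domain $U$ a \emph{subsolution} for $h$ if $H_{\bd U}<h$ everywhere on $\bd U$. If there is an $h$-PMC, then $h+t$ has a subsolution for every $t>0$. Our first theorem says that, for generic bounded functions, this is the only condition. Let $C_b^\infty$ be the space of smooth functions which are bounded together with each of their derivatives, with the topology of uniform convergence of each derivative.

\begin{theorem}\label{main1}
Let $3\le n+1\le 7$, and let $\mathcal U\subset C_b^\infty(\R^{n+1})$ be the open set of functions which have a subsolution. There is an open, dense subset of $\mathcal U$ in which every function $h$ admits a closed, embedded $h$-PMC. No function $h$ outside the closure of $\mathcal U$ admits an $h$-PMC.
\end{theorem}

This answers the above question in $C^\infty_b$ up to a nowhere dense set. No sign condition is imposed, and $\mathcal U$ contains every $h$ with $\inf h>0$. Some exceptional set is needed: an $h$-PMC $\bd\Omega$ satisfies $\int_\Omega\nabla h=0$, which is impossible for $h=2+\tanh x_1$. Theorem \ref{main1} does not control the topology of the hypersurface, and being a generic statement it does not contain the results of \cite{Maz} for individual functions. It does have the following consequence for each individual function.

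\begin{corollary}\label{identity}
Let $3\le n+1\le 7$ and let $h\colon\R^{n+1}\to\R$ be bounded and uniformly continuous. Then
\[
\inf_U\,\max_{\bd U}\,|H-h|=\inf_U\,\max_{\bd U}\,(H-h)_+,
\]
where $U$ ranges over all non-empty, bounded, smooth domains.
\end{corollary}

\subsection{CMC Hypersurfaces in Manifolds of Bounded Geometry}
Min-max theory has produced CMC hypersurfaces with prescribed mean curvature in several classes of non-compact manifolds. These include asymptotically flat $3$-manifolds satisfying an energy gap \cite{Maz}, asymptotically flat and hyperbolic $3$-manifolds with a scalar curvature bound \cite{MZ}, and manifolds of finite volume \cite{Stryker}, \cite{DCLZZ}. Our second theorem needs no model at infinity and no energy gap.

A complete manifold has bounded geometry if its injectivity radius is positive and its curvature is bounded together with each covariant derivative. By a \emph{limit} of $(M,g,h)$ we mean a smooth pointed limit of $(M,g,h,p_j)$ for some sequence of points $p_j$. In particular $(M,g,h)$ is a limit of itself. For positive $h$ define
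\[
\lambda_*=\inf_U\,\max_{\bd U}\frac{H}{h},\qquad
\lambda_{\rm Ch}=\inf_U\frac{\area(\bd U)}{\int_U h}.
\]
When $h=1$, the second number is the Cheeger constant of $M$.

\begin{theorem}\label{main2}
Let $(M^{n+1},g)$ be a non-compact manifold of bounded geometry with $3\le n+1\le7$, and let $h\in C_b^\infty(M)$ satisfy $\inf h>0$. For almost every $\lambda>\lambda_*$, some limit $(M_\infty,g_\infty,h_\infty)$ contains a $\lambda h_\infty$-PMC. For $\lambda<\lambda_*$ no limit contains one. Moreover $\lambda_*\le\lambda_{\rm Ch}$.
\end{theorem}

\begin{corollary}\label{cocompact}
Assume in addition that the isometries preserving $h$ act cocompactly. Then $M$ contains a $\lambda h$-PMC for almost every $\lambda>\lambda_*$. It contains one for
\begin{itemize}
\item[(i)] every $\lambda>nk$, if $h=1$ and $\operatorname{Ric}\ge-nk^2$ with $k\ge 0$, and
\item[(ii)] every $\lambda>0$, if $M$ is Euclidean space and $\max h<\frac{n+1}{n}\min h$.
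\end{itemize}
\end{corollary}

\begin{corollary}\label{genericmetric}
Fix $c>0$ and a non-compact manifold $M^{n+1}$ with $3\le n+1\le 7$. Consider the metrics of bounded geometry on $M$ in which $c$ has a subsolution. These include all such metrics with Cheeger constant less than $c$. Among them, the metrics admitting a closed, embedded $c$-CMC contain a set which is open and dense in the uniform $C^\infty$ topology.
\end{corollary}

Corollary \ref{cocompact} applies to infinite normal covers of closed manifolds and to non-compact homogeneous spaces. In simply connected homogeneous $3$-manifolds much more is known, by work of Meeks, Mira, P\'erez, and Ros \cite{MMPR}. The corollary is an analog for hypersurfaces of the theorem of Contreras \cite{Con} on contractible periodic orbits at almost every subcritical energy.

\subsection{A Periodic Obstruction}
It is natural to expect that the words ``almost every'' are an artifact of the proof. Indeed, Arnold \cite{Ar} deduced from the Conley-Zehnder theorem \cite{CZ} that \emph{every} positive periodic function on $\R^2$ is the curvature of a closed convex curve. Our third theorem shows that this fails in all higher dimensions.

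\begin{theorem}\label{main3}
Let $n+1\ge3$.
\begin{itemize}
\item[(i)] There is a smooth, positive, $\Z^{n+1}$-periodic function $h$ on Euclidean space $\R^{n+1}$ which admits no $h$-PMC.
\item[(ii)] There is a smooth $\Z^{n+1}$-periodic metric on $\R^{n+1}$ which admits no $1$-CMC.
\end{itemize}
\end{theorem}

In both cases $\lambda_{\rm Ch}=0$, so the exceptional set in Corollary \ref{cocompact} can be non-empty. The non-existence holds without any restriction on area, index, or topology. Part (ii) gives a metric on the torus $T^{n+1}$ with no null-homotopic, closed, embedded hypersurface of mean curvature one.

\subsection{Outline of Proof}
An $h$-PMC is a critical point of
\[
A^h(\Omega)=\area(\bd\Omega)-\int_\Omega h .
\]
If $A^h$ controls the volume, we minimize it outside a subsolution. Otherwise there is a mountain pass, and compactness can fail in two ways: the solutions can drift to infinity, or their volume can become unbounded. As in \cite{Maz}, we solve a sequence of compact approximate problems and use Struwe's monotonicity trick \cite{Struwe}. The approximate problems contain a penalty which grows slowly with the distance from a base point. We tie its slope to the parameter by taking it to be $e^{-j\lambda}$. A single bound on the derivative of the width then bounds the volume of the solution, and also forces the solution to lie where the penalty is of size $1/j$. The derivative of the width is computed by a Sard-type lemma, which lets us use the min-max theorem without reopening its proof.

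For Theorem \ref{main3}, we take $h$ to be a very small constant outside a lattice of vertical channels. Each channel is tuned so that a solid cylinder inside it has energy exactly zero per unit length. A bubble contained in a channel is then forced to be infinitely long, and a bubble lying across a channel is forced to grow an infinitely long finger. Related fingers appear in the work of Caffarelli and Monneau \cite{CaMo} on forced mean curvature flow. It follows that a closed solution has a hole at each channel. We show that such a solution lies in a thin slab away from the channels, and then use barriers to confine it to a single cell of the lattice, where it cannot exist.

\subsection{Organization}
Section \ref{background} fixes notation and quotes the min-max theory we need. Section \ref{tools} proves three general propositions. Section \ref{euclid} proves Theorem \ref{main1}, Section \ref{bounded} proves Theorem \ref{main2}, and Section \ref{examples} proves Theorem \ref{main3}.

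\section{Background and Notation}\label{background}

Ambient manifolds are connected and orientable. Until Section \ref{examples} their dimension satisfies $3\le n+1\le7$.

\begin{defn}\label{pmcdef}
Let $\Omega$ be a bounded open set whose boundary $\Sigma$ is non-empty and is the image of an immersion $\iota$ of a closed $n$-manifold $S$ with unit normal $\nu$. Then $\Sigma$ is \emph{almost embedded} if
\begin{itemize}
\item[(i)] near each point, the sheets of $\Sigma$ are ordered graphs $u_1\le\dots\le u_m$,
\item[(ii)] the touching set $T=\{p\in S:\iota(p)=\iota(q)\text{ for some }q\ne p\}$ has measure zero, and
\item[(iii)] away from $\iota(T)$, the set $\Omega$ lies on exactly one side of $\Sigma$, and $\nu$ points out of $\Omega$.
\end{itemize}
It is an \emph{$h$-PMC} if in addition its mean curvature with respect to $\nu$ is $h$. A \emph{piece} of $\Omega$ is the intersection of $\Omega$ with a component of $\cl\Omega$.
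\end{defn}

\begin{defn}
A smooth function on a closed manifold is \emph{admissible} if it is positive, or if it is a Morse function whose zero set is a smooth hypersurface with mean curvature vanishing to at most finite order.
\end{defn}

Let $N$ be a closed Riemannian manifold and let $U\subset N$ be a smooth domain. The sublevel sets of a Morse function on $\cl U$ give a path $\{U_t\}_{t\in[0,1]}$ of Caccioppoli sets from $\emptyset$ to $U$, which is continuous in the $\mathbf F$-topology. Let $\Pi$ be its homotopy class relative to the endpoints, in the sense of \cite[Section 1.1]{Z}. The elements of $\Pi$ are sequences of paths $\{\Phi_i\}$, and $\Pi$ depends neither on $h$ nor on the metric.

\begin{defn}
The \emph{width} of $A^h$ associated to $U$ is
\[
\omega=\inf_{\{\Phi_i\}\in\Pi}\ \limsup_{i\to\infty}\ \sup_{t\in[0,1]}A^h(\Phi_i(t)).
\]
\end{defn}

Clearly $\omega\le\sup_tA^h(U_t)$, and $\omega>0$ by the isoperimetric inequality for small volumes. The next two results are due to Zhou and Zhu \cite{ZZ} and Zhou \cite[Theorem 1.7 and Sections 2--3]{Z}. The index is understood as in \cite{Z}.

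\begin{theorem}\label{minmax}
Assume that $h$ is admissible, that $A^h(U)<0$, and that $A^h(N)\neq\omega$. Then there is an $h$-PMC $\bd\Omega$ of index at most one with $A^h(\Omega)=\omega$.
\end{theorem}

\begin{theorem}\label{compactness}
Suppose that $g_j\to g$ and $h_j\to h>0$ smoothly. Let $\bd\Omega_j$ be $h_j$-PMCs for $g_j$ which lie in a fixed compact set, have bounded area, and have index at most one. Then a subsequence converges, with multiplicity one, to an $h$-PMC $\bd\Omega$ of index at most one, and $A^{h_j}(\Omega_j)\to A^h(\Omega)$.
\end{theorem}

\begin{rem}
The statements in \cite{Z} are formulated for the second type of admissible function. That hypothesis serves to control touching sets and minimal components, and the theory in \cite{ZZ} covers positive functions as well; compare \cite{Dey} and \cite{Maz}. The normalization $\int_Nh\ge0$ in \cite{Z} can be arranged by replacing $(h,\Omega)$ with $(-h,N\setminus\Omega)$, which changes the functional by a constant.
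\end{rem}

\begin{lem}\label{diam}
Let $\Sigma=\bd\Omega$ be almost embedded with $|H|\le C$ in a manifold of bounded geometry. There is an $\alpha>0$, depending only on $C$ and the geometry bounds, such that $\area(\Sigma\cap B_{1/2}(p))\ge\alpha$ for all $p\in\Sigma$, and such that each piece of $\Omega$ has diameter at most $2\alpha^{-1}(\area(\Sigma)+\vol(\Omega))$.
\end{lem}

\begin{proof}
The first claim is the monotonicity formula. If $p\in\cl\Omega$, then $B_{1/2}(p)$ either lies in $\Omega$ or meets $\Sigma$. After decreasing $\alpha$, in both cases
\begin{equation}\label{density}
\area(\Sigma\cap B_1(p))+\vol(\Omega\cap B_1(p))\ge\alpha .
\end{equation}
A connected set of diameter $D$ contains at least $D/2$ points at mutual distance at least $2$. This gives the second claim.
\end{proof}

\section{Three General Propositions}\label{tools}

\subsection{The Derivative of the Width}
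Marques, Neves, and Song \cite{MNS} computed the derivative of the width along generic paths of metrics. We need a version of their formula for an arbitrary family. It rests on the following lemma, which is proved in the same way as Sard's theorem.

\begin{lem}\label{sard}
Let $F(x,\tau)$ be smooth on an open subset of $\R^m\times\R$, and let $\omega$ be any real function on an interval. Let $Z$ be the set of $(x,\tau)$ such that $\omega$ is differentiable at $\tau$ and
\[
\bd_xF(x,\tau)=0,\qquad F(x,\tau)=\omega(\tau),\qquad \bd_\tau F(x,\tau)\ne\omega'(\tau).
\]
Then the projection of $Z$ to the $\tau$-axis has measure zero.
\end{lem}

\begin{proof}
We use induction on $m$. If $m=0$, the points of $Z$ are isolated zeros of $F-\omega$, and so $Z$ is countable. Suppose $m\ge1$. Let $Z_0\subset Z$ consist of the points where $\bd_xF$ vanishes to infinite order as a function of $(x,\tau)$.

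Each point of $Z\setminus Z_0$ lies on one of the countably many hypersurfaces $S_G=\{G=0,\ dG\ne0\}$, where $G$ is a partial derivative, possibly of order zero, of a component of $\bd_xF$. The critical values of $\tau|_{S_G}$ have measure zero. The regular points of $\tau|_{S_G}$ are covered by countably many charts of the form $(x',\tau)\in\R^{m-1}\times\R$. At a point of $Z$ we have $\bd_xF=0$, and so the restriction of $F$ to such a chart again satisfies the three displayed conditions. By induction, the projection of $Z\setminus Z_0$ has measure zero.

The set $Z_0$ is a countable union of sets $Z_l$, precompact in the domain of $F$, such that
\[
|\omega(\tau')-\omega(\tau)-\bd_\tau F(x,\tau)(\tau'-\tau)|\ge|\tau'-\tau|/l
\]
whenever $(x,\tau)\in Z_l$ and $|\tau'-\tau|\le1/l$. Suppose $(x,\tau)$ and $(x',\tau')$ are points of $Z_l$ in a cube of small side $r$. Since $\bd_xF$ is flat at $(x,\tau)$,
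\begin{align*}
\omega(\tau')=F(x',\tau')&=F(x,\tau')+O(r^{m+2})\\
&=\omega(\tau)+\bd_\tau F(x,\tau)(\tau'-\tau)+O(r|\tau'-\tau|+r^{m+2}).
\end{align*}
Hence $|\tau'-\tau|=O(r^{m+2})$. As $Z_l$ is covered by $O(r^{-m-1})$ such cubes, its projection has outer measure $O(r)$. Now let $r\to0$.
\end{proof}

\begin{prop}\label{derivative}
Let $(g_\tau,h_\tau)$ be a smooth one-parameter family of metrics and functions on a closed manifold, and let $A_\tau$ be the associated functionals. Let $\omega$ be a monotone function of $\tau$. Then for almost every $\tau$, every $h_\tau$-PMC $\bd\Omega$ in the metric $g_\tau$ with $A_\tau(\Omega)=\omega(\tau)$ satisfies
\[
(\bd_\tau A_\tau)(\Omega)=\omega'(\tau).
\]
\end{prop}

\begin{proof}
Fix a PMC $\iota_0\colon S\to\bd\Omega_0$ for a parameter $\tau_0$. Up to reparametrization, nearby immersions are normal graphs of functions $v\in C^{2,\alpha}(S)$. Define $A_\tau(v)$ to be the area of the graph, minus the integral of $h_\tau$ over $\Omega_0$, minus the signed integral of $h_\tau$ between $\iota_0$ and the graph. This agrees with $A_\tau(\Omega)$ when the graph is an almost embedded boundary $\bd\Omega$ with the corresponding normal.

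The Jacobi operator of $\iota_0$ has a finite dimensional kernel $K$. By Lyapunov-Schmidt reduction, there is a smooth map $\Xi$ from a neighborhood of $(0,\tau_0)$ in $K\times\R$ to $C^{2,\alpha}(S)$ such that each small critical point of $A_\tau$, for $\tau$ near $\tau_0$, has the form $v=\Xi(x,\tau)$. Put $F(x,\tau)=A_\tau(\Xi(x,\tau))$. At such a critical point the chain rule gives $\bd_xF=0$ and $\bd_\tau F=(\bd_\tau A_\tau)(v)$. So Lemma \ref{sard} proves the proposition for PMCs in a neighborhood of $(\iota_0,\tau_0)$.

There are countably many diffeomorphism types of $S$, and the space of smooth co-oriented immersions of each is second countable. Therefore countably many of these neighborhoods cover all PMCs for all parameters.
\end{proof}

\subsection{Separating the Sheets}
A PMC is called non-degenerate if its Jacobi operator is invertible. By the implicit function theorem, an embedded, non-degenerate PMC persists under small changes of $g$ and $h$.

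\begin{prop}\label{separate}
Let $\Sigma$ be an $h$-PMC. There are functions $h'$ arbitrarily close to $h$, and equal to $h$ outside a fixed compact set, which admit an embedded, non-degenerate $h'$-PMC smoothly close to $\Sigma$. The same holds if $h$ is kept fixed and the metric is perturbed instead.
\end{prop}

\begin{proof}
Suppose $\iota(p)=\iota(q)$ with $p\ne q$. The sheet through $q$ lies on one side of the sheet through $p$. Let $e(p,q)$ be the unit normal pointing to that side; it is well defined since $T$ has measure zero. Say that a function $\phi$ defined near $T$ \emph{separates} if
\[
\la\phi(q)\nu(q)-\phi(p)\nu(p),\,e(p,q)\ra>0
\]
for all such pairs. These pairs form a compact set, so the condition is open in $C^0(T)$. A variation of $\iota$ whose initial normal speed separates is embedded for small positive times, because each difference $u_k-u_i\ge0$ with $k>i$ has positive time derivative wherever it vanishes. Locally, moving the $i$th sheet upward with speed $i$ gives a separating function. An ambient partition of unity then gives a smooth separating function $\phi_0$ on $S$.

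Let $L$ be the Jacobi operator and let $W\subset S$ be a smooth neighborhood of $T$ of small measure. Then the Dirichlet problem for $L$ on $W$ is uniquely solvable. Let $\phi$ solve $L\phi=0$ in $W$ with $\phi=\phi_0$ on $\bd W$. The function $\phi-\phi_0$ vanishes on $\bd W$ and $L(\phi-\phi_0)$ is bounded independently of $W$, so $\|\phi-\phi_0\|_\infty\to0$ as the measure of $W$ tends to zero. Thus we can fix $W$ so that $\phi$ separates. The implicit function theorem gives functions $v_\eps=\eps\phi+O(\eps^2)$ on $W$ whose graphs have mean curvature exactly $h$.

Multiply $v_\eps$ by a cutoff function which is supported in $W$ and equals one near $T$. For small $\eps>0$, the resulting graph $\Sigma_\eps$ is an embedded boundary. The error $E=H_{\Sigma_\eps}-h$ tends to zero smoothly, and is supported in a fixed compact subset of $S\setminus T$. That subset has a fixed tubular neighborhood which meets no other sheet. Hence $E$ extends to a small ambient function, supported in this neighborhood, such that $\Sigma_\eps$ is an $(h+E)$-PMC. Now fix $\eps$. Let $d$ be a compactly supported smooth function equal to the signed distance near $\Sigma_\eps$. Adding $\mu d$ to $h+E$ leaves $\Sigma_\eps$ a PMC and shifts its Jacobi operator by $\mu$. So $\Sigma_\eps$ is non-degenerate for all small $\mu\ne0$.

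To perturb the metric instead, recall that the mean curvature for $e^{2\varphi}g$ is $e^{-\varphi}(H+n\bd_\nu\varphi)$. First take a small $\varphi$, supported in the same tubular neighborhood, with $\varphi=0$ and $n\bd_\nu\varphi=-E$ on $\Sigma_\eps$. Then take $\varphi=\mu d^2$, which shifts the Jacobi operator by a non-zero multiple of $\mu$.
\end{proof}

\subsection{The Coercive Case}

\begin{prop}\label{coercive}
Let $M$ be non-compact with bounded geometry and let $h\in C_b^\infty(M)$ have a subsolution $U$. Assume there is a $t>0$ such that $A^h(\Omega)\ge t\vol(\Omega)$ for all bounded Caccioppoli sets $\Omega$. Then there is an embedded $h$-PMC.
\end{prop}

\begin{proof}
Let $B$ be a large ball, and let $\Omega$ minimize $A^h$ subject to $U\subset\Omega\subset B$. Since $A^h(\Omega)\le A^h(U)$, the volume and boundary area of $\Omega$ are bounded independently of $B$. Since $H_{\bd U}<h$, the maximum principle shows that $\bd\Omega$ does not touch $\bd U$. By regularity theory, $\bd\Omega\cap B$ is smooth and embedded with mean curvature $h$. The estimate (\ref{density}) holds at points of $\cl\Omega$ at distance more than one from $\bd B$. Therefore a piece of $\Omega$ which meets $U$ stays within a fixed distance of $U$. For large $B$, its boundary is the required $h$-PMC.
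\end{proof}

\section{PMCs in $\R^{n+1}$}\label{euclid}

\subsection{Set Up}
Fix $h\in\mathcal U$. Our goal is to approximate $h$ by functions which admit a PMC. If $A^{h+t}$ is non-negative for some $t>0$, then $h$ itself admits one by Proposition \ref{coercive}. So assume that $A^{h+t}$ takes negative values for every $t>0$.

Fix numbers $0<t_0<t_1<1$ and a bounded smooth domain $U$ with $A^{h+t_0}(U)<0$. Let $K=\sup|h|+3$ and $\psi(x)=(1+|x|^2)^{1/2}$. Choose a smooth, non-decreasing function $\beta$ with $\beta(y)=y$ for $y\le K$ and $\beta(y)=K+1$ for $y\ge K+2$.

\subsection{The Approximate Problems}
For each integer $j$, let $\zeta_j$ be a compactly supported cutoff function with $|\nabla\zeta_j|\le1$ which equals one on $\{e^{-jt_1}\psi\le K+2\}$. For $t\in[t_0,t_1]$ set
\[
f_{j,t}=\zeta_jh+t-\beta(e^{-jt}\psi).
\]
Outside a ball depending only on $j$, this function is a constant less than $-2$. We regard it as a function on a flat torus $N_j$, obtained from a very large cube.

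\begin{lem}\label{generic}
There is a function $e_j$ on $N_j$ with $\|e_j\|_{C^j}\le1/j$ such that $f_{j,t}+e_j$ is admissible for almost every $t$.
\end{lem}

\begin{proof}
Let $\mathcal E$ be a finite dimensional space of smooth functions on $N_j$ which realizes every $2$-jet at every point. Fix $t$. By parametric transversality, for almost every $e\in\mathcal E$ the function $f_{j,t}+e$ is Morse, zero is a regular value of it, and zero is a regular value of the mean curvature of its zero set. The lemma follows from Fubini's theorem.
\end{proof}

\begin{prop}\label{approx1}
For all large $j$ there is a $\tau_j\in(t_0,t_1)$ and an $f_j$-PMC $\bd\Omega_j$ in $N_j$, where $f_j=f_{j,\tau_j}+e_j$, such that
\[
\area(\bd\Omega_j)+\vol(\Omega_j)+j\int_{\Omega_j}y_j\beta'(y_j)\le C,\qquad y_j=e^{-j\tau_j}\psi .
\]
The constant $C$ does not depend on $j$.
\end{prop}

\begin{proof}
Let $A_{j,t}$ be the functional for $f_{j,t}+e_j$, and let $\omega_j(t)$ be its width associated to $U$. On $\cl U$ we have $f_{j,t}+e_j\to h+t$ uniformly. So for large $j$ we have $A_{j,t}(U)<0$ and $0<\omega_j(t)\le\Lambda$, where $\Lambda$ is independent of $j$, of $t$, and of the size of the torus. We take the torus so large that $A_{j,t}(N_j)>\Lambda$. With $y=e^{-jt}\psi$,
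\[
-\bd_tA_{j,t}(\Omega)=\vol(\Omega)+j\int_\Omega y\beta'(y)\ge0 .
\]
Hence $\omega_j$ is non-increasing, and $|\omega_j'|\le2\Lambda/(t_1-t_0)$ on a set of positive measure. Choose $\tau_j$ in this set so that the conclusions of Lemma \ref{generic} and Proposition \ref{derivative} hold. Theorem \ref{minmax} gives a PMC $\bd\Omega_j$ with energy $\omega_j(\tau_j)$, and Proposition \ref{derivative} bounds the last two terms. Finally, $\area(\bd\Omega_j)=\omega_j(\tau_j)+\int_{\Omega_j}f_j$ is bounded as well.
\end{proof}

\subsection{Finding the PMC}
The functions $f_j$ are uniformly bounded in $C^1$. Let $\Theta_j$ be a piece of $\Omega_j$. By Lemma \ref{diam} its diameter is at most a constant $D$, so it lifts to a bounded set in $\R^{n+1}$.

\begin{prop}\label{small}
The penalty satisfies $\sup_{\Theta_j}y_j\to0$ as $j\to\infty$.
\end{prop}

\begin{proof}
A bounded set in $\R^{n+1}$ has a boundary point with positive mean curvature. At such a point of $\bd\Theta_j$ we have $f_j>0$, which forces $y_j<K-1$. Since $|\nabla y_j|\le e^{-jt_0}$, it follows that $y_j<K$ on $\Theta_j$ for large $j$. Therefore $\int_{\Theta_j}y_j\le C/j$.

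Next apply the first variation formula to $X(x)=x-x_0$ with $x_0\in\Theta_j$. This gives
\[
n\area(\bd\Theta_j)=\int_{\Theta_j}\div(f_jX)\le C(1+D)\vol(\Theta_j).
\]
By the isoperimetric inequality, $\vol(\Theta_j)\ge v$ for some $v>0$ independent of $j$. Thus $\sup_{\Theta_j}y_j\le C/(jv)+De^{-jt_0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $\chi_j$ be a standard radial cutoff function, centered at a point of $\Theta_j$, which falls from one to zero between radii $D+1$ and $D+2$. Define
\[
\hat h_j=h+\chi_j\,(\tau_j-y_j+e_j).
\]
Then $\hat h_j=f_j$ near $\cl\Theta_j$, so $\bd\Theta_j$ is an $\hat h_j$-PMC. By Proposition \ref{small}, for each $k$,
\[
\limsup_{j\to\infty}\|\hat h_j-h\|_{C^k(\R^{n+1})}\le C(n,k)\,t_1 .
\]
Since $t_1$ was arbitrary, the functions which admit a PMC are dense in $\mathcal U$. By Proposition \ref{separate}, the functions which admit an embedded, non-degenerate PMC are also dense in $\mathcal U$, and they form an open set.

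Conversely, suppose there is an $h$-PMC and let $t>0$. The nearby embedded hypersurfaces from Proposition \ref{separate} bound subsolutions for $h+t$. Hence $h\in\cl{\mathcal U}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{identity}]
Both sides depend continuously on $h$ in the uniform norm, so we may assume $h\in C_b^\infty$. The left side is at least the right side. If $a$ is larger than the right side, then $h+a\in\mathcal U$. By Theorem \ref{main1} there are smooth domains on whose boundary $|H-h-a|$ is arbitrarily small. So the left side is at most $a$.
\end{proof}

\section{PMCs in Manifolds of Bounded Geometry}\label{bounded}

In a general manifold the above lower bound on volume is not available. We therefore put the penalty in the area term.

\subsection{Set Up}
Let $(M,g)$ and $h$ be as in Theorem \ref{main2}. Fix numbers $\lambda_{\rm Ch}<\lambda_0<\lambda_1$ and a bounded smooth domain $U$ with $A^{\lambda_0h}(U)<0$. Smoothing a distance function gives a proper function $\psi\ge1$ whose derivatives of each positive order are bounded. Set $R_j=e^{j\lambda_1}$.

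\begin{lem}
There are closed manifolds $(N_j,g_j)$ of uniformly bounded geometry, and smooth functions $h_j$ and $\psi_j$ on $N_j$, such that
\begin{itemize}
\item[(i)] $N_j$ contains $\{\psi\le R_j\}$ isometrically, and $h_j=h$ and $\psi_j=\psi$ there,
\item[(ii)] $\psi_j\ge R_j$ on the rest of $N_j$, and
\item[(iii)] $h_j>0$, and $h_j$, $1/h_j$, and $|\nabla\psi_j|$ are uniformly bounded.
\end{itemize}
\end{lem}

\begin{proof}
Let $N_j$ be the double of a compact, connected, smooth domain containing $\{\psi\le R_j+4\}$, and extend $g$ from this domain to any metric $\tilde g$ on $N_j$. Let $\rho$ be a fixed cutoff function of $\psi-R_j$ which equals one on $\{\psi\le R_j+2\}$ and vanishes off $\{\psi\le R_j+3\}$. Put $\sigma=\rho+\delta(1-\rho)$ and $g_j=\sigma^{-2}\tilde g$. The function $\sigma\le1$ has bounded derivatives with respect to $g$. Hence near a point $p$ in the support of $\rho$, the metric $g_j$ is uniformly equivalent, with all derivatives, to the dilated metric $\sigma(p)^{-2}g$. Elsewhere $g_j=\delta^{-2}\tilde g$. So $g_j$ has uniformly bounded geometry if $\delta=\delta_j$ is small enough. Finally let $h_j=\rho h+1-\rho$, and let $\psi_j$ be a smoothing of $\min(\psi,R_j+1)$, extended as a constant.
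\end{proof}

\subsection{The Approximate Problems}
For $\lambda\in[\lambda_0,\lambda_1]$ put $a=1+e^{-j\lambda}\psi_j$, and define
\[
A_{j,\lambda}(\Omega)=\int_{\bd\Omega}a-\lambda\int_\Omega h_j,
\]
where the integrals are taken in the metric $g_j$. This is the functional associated to the metric $a^{2/n}g_j$ and the positive function $\lambda h_ja^{-(n+1)/n}$. In the metric $g_j$, its critical points have mean curvature $(\lambda h_j-\bd_\nu a)/a$, which is uniformly bounded.

Let $\omega_j(\lambda)$ be the width associated to $U$. Since $a\to1$ on $\cl U$, for large $j$ we have $A_{j,\lambda}(U)<0$ and $0<\omega_j(\lambda)\le\Lambda$, with $\Lambda$ independent of $j$ and $\lambda$. Also $A_{j,\lambda}(N_j)<0$.

\begin{prop}\label{approx2}
For almost every $\lambda\in[\lambda_0,\lambda_1]$ there is a constant $C$ with the following property. For infinitely many $j$, the functional $A_{j,\lambda}$ has an almost embedded critical point $\Omega_j$ of index at most one with $A_{j,\lambda}(\Omega_j)=\omega_j(\lambda)$ and
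\[
\area(\bd\Omega_j)+\vol(\Omega_j)+j\int_{\bd\Omega_j}e^{-j\lambda}\psi_j\le C .
\]
\end{prop}

\begin{proof}
We compute
\[
-\bd_\lambda A_{j,\lambda}(\Omega)=\int_\Omega h_j+j\int_{\bd\Omega}e^{-j\lambda}\psi_j\ge0 .
\]
So $\omega_j$ is non-increasing and $\int_{\lambda_0}^{\lambda_1}|\omega_j'|\le\Lambda$. By Fatou's lemma, $\liminf_j|\omega_j'(\lambda)|$ is finite for almost every $\lambda$. Discard also the exceptional sets of Proposition \ref{derivative} for every $j$. For the remaining $\lambda$, Theorem \ref{minmax} gives $\Omega_j$, and Proposition \ref{derivative} bounds the last two terms along a subsequence. The area is at most $\Lambda+\lambda\int_{\Omega_j}h_j$.
\end{proof}

\subsection{Finding the PMC}

\begin{prop}\label{limit}
For almost every $\lambda\in[\lambda_0,\lambda_1]$, some limit of $(M,g,h)$ contains a $\lambda h_\infty$-PMC $\bd\Theta$ of index at most one with $A^{\lambda h_\infty}(\Theta)\le\Lambda$.
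\end{prop}

\begin{proof}
Take $\lambda$ and $\Omega_j$ as in Proposition \ref{approx2}. Let $\Theta_j$ be a piece of $\Omega_j$ of least energy, so that $A_{j,\lambda}(\Theta_j)\le\Lambda$. Choose $p_j\in\bd\Theta_j$. By Lemma \ref{diam}, the sets $\Theta_j$ have bounded diameter and $\bd\Omega_j$ has area at least $\alpha$ in $B_{1/2}(p_j)$. Therefore
\[
e^{-j\lambda}\psi_j(p_j)\le\frac{C}{\alpha j}+Ce^{-j\lambda}\to0 .
\]
Outside $\{\psi\le R_j\}$ we have $e^{-j\lambda}\psi_j\ge1$. So any ball of fixed radius about $p_j$ eventually lies in the part of $N_j$ which agrees with $M$, and $a\to1$ smoothly on it. Pass to a subsequence so that $(M,g,h,p_j)$ converges, and apply Theorem \ref{compactness} to $\Theta_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
If $\lambda_*<\lambda<\lambda_{\rm Ch}$, then $\lambda h$ has a subsolution and $A^{\lambda h}(\Omega)\ge(\lambda_{\rm Ch}-\lambda)\int_\Omega h$. So Proposition \ref{coercive} gives a solution in $M$ itself. Proposition \ref{limit} gives a solution in a limit for almost every $\lambda>\lambda_{\rm Ch}$.

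Conversely, suppose a limit contains a $\lambda h_\infty$-PMC. Make it embedded by Proposition \ref{separate}, and move it to $M$ by the maps defining the limit. This gives smooth domains in $M$ on whose boundary $H/h$ is arbitrarily close to $\lambda$. Hence $\lambda\ge\lambda_*$. Together with Proposition \ref{limit}, this also shows that $\lambda_*\le\lambda_{\rm Ch}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cocompact}]
Every limit is isometric to $(M,g,h)$, which gives the first statement. In case (i), volume comparison gives $\lambda_{\rm Ch}\le nk$, and in case (ii) we have $\lambda_{\rm Ch}=0$. So we can choose $\lambda_0<\lambda<\lambda_1$ as above. Proposition \ref{limit} gives $\mu_i\to\lambda$ and $\mu_ih$-PMCs $\bd\Theta_i$ of index at most one and energy at most $\Lambda$.

We claim there is a $\kappa<1$ such that $\mu_i\int_{\Theta_i}h\le\kappa\area(\bd\Theta_i)$ for large $i$. In case (i), the Heintze-Karcher inequality \cite{HK} gives
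\[
\vol(\Theta_i)\le\area(\bd\Theta_i)\int_0^{b}y(t)^n\,dt,
\]
where $y''=k^2y$, $y(0)=1$, $y'(0)=-\mu_i/n$, and $b$ is the first zero of $y$. Since $\mu_i>nk$, we have $y(t)<e^{-\mu_it/n}$ on $(0,b]$. So the integral is less than $1/\mu_i$. The same is true with $\lambda$ in place of $\mu_i$, and the claim follows by continuity. In case (ii) the Heintze-Karcher inequality gives the claim with $\kappa=n\max h/((n+1)\min h)$.

Consequently $\area(\bd\Theta_i)\le\Lambda/(1-\kappa)$, and the volumes and diameters are bounded as well. Move the $\Theta_i$ into a fixed compact set by isometries and apply Theorem \ref{compactness}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{genericmetric}]
Take $h=1$. The constant $c$ has a subsolution exactly when $c>\lambda_*$, and this holds if $c>\lambda_{\rm Ch}$. Given such a metric $g$, choose $c'$ close to $c$ such that a limit $(M_\infty,g_\infty)$ contains a $c'$-CMC $\bd\Theta$. There are embeddings $\Psi_j$ of a neighborhood of $\cl\Theta$ into $M$ with $\Psi_j^*g\to g_\infty$. Using a fixed cutoff function, replace $g$ by $(\Psi_j)_*g_\infty$ near $\Psi_j(\cl\Theta)$. Then multiply the metric by $(c'/c)^2$. For large $j$ the result is uniformly close to $g$ and contains a $c$-CMC. By Proposition \ref{separate}, a further small perturbation makes this CMC embedded and non-degenerate, and the existence of such a CMC is an open condition.
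\end{proof}

\section{Examples}\label{examples}

In this section we prove Theorem \ref{main3}. The argument uses no min-max theory, and $n\ge2$ is arbitrary. Points are written $(x,z)\in\R^n\times\R$.

\subsection{Set Up}
Fix a smooth function $F_0\colon[0,\infty)\to[0,1]$ such that
\begin{itemize}
\item[(i)] $r^{n-1}F_0(r)$ is non-decreasing, vanishes for $r\le\frac12$, and is constant for $r\ge2$,
\item[(ii)] $F_0(r)=1-(r-1)^2$ near $r=1$, and $F_0(r)<1$ for $r\ne1$.
\end{itemize}
These conditions are compatible because (ii) gives $(r^{n-1}F_0)'=n-1>0$ at $r=1$. Let $R$ be a large number. On $[0,15nR]$ define
\[
F(r)=\mu\Big(F_0(r)+\frac{r}{nR^n}\Big),\qquad k(r)=r^{1-n}\big(r^{n-1}F(r)\big)',
\]
where $\mu>0$ is chosen so that $\max F=1$. For large $R$, the number $\mu$ is close to one and the maximum is attained at a unique point $r_0\in(\frac12,2)$. Put $\eps=\mu R^{-n}$. Then $k\ge\eps$ everywhere, and $k=\eps$ for $r\le\frac12$ and for $r\ge2$.

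Let $\Gamma=30nR\,\Z^n$ and $d(x)=\dist(x,\Gamma)$. We consider two problems.
\begin{itemize}
\item[(A)] The metric is Euclidean, and the prescribed mean curvature is $h(x,z)=k(d(x))$, where we set $k(r)=\eps$ for $r>15nR$.
\item[(B)] The prescribed mean curvature is the constant $\eps$. In cylindrical coordinates about each line $\{p\}\times\R$ with $p\in\Gamma$, the metric is
\[
g=\phi^2(dr^2+dz^2)+\phi^{-\frac2{n-1}}\,r^2g_{S^{n-1}},\qquad\phi=k(r)/\eps,
\]
for $\frac12\le r\le2$. It is Euclidean elsewhere.
\end{itemize}
The data are smooth and periodic, and they are invariant under translations and reflections of $z$. After rescaling, Theorem \ref{main3} is the statement that neither problem has a solution when $R$ is large.

The two problems coincide on $\{d\ge2\}$. They also coincide for hypersurfaces of revolution about one of the lines $\{p\}\times\R$. Indeed, such a hypersurface has the same area in $g$ as in the Euclidean metric, while the volume element of $g$ is $\phi$ times the Euclidean one. So its two mean curvatures are related by $H_g=H_{\rm euc}/\phi$. This allows us to treat (A) and (B) simultaneously.

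There are three explicit, unbounded solutions of revolution about each line $\{p\}\times\R$. The first is the cylinder $r=r_0$, since $k(r_0)=(n-1)/r_0$. The other two are the graphs, with upward normal, of functions $w_-$ on $\{r<r_0\}$ and $w_+$ on $\{r_0<r<15nR\}$ which satisfy
\[
w_\pm'=-\frac{F}{\sqrt{1-F^2}} .
\]
Since $1-F^2=O((r-r_0)^2)$,
\begin{equation}\label{blowup}
w_-\to-\infty\ \text{ as }r\uparrow r_0,\qquad w_+\to+\infty\ \text{ as }r\downarrow r_0 .
\end{equation}

From now on, suppose for contradiction that $\Sigma=\bd\Omega$ is a solution of (A) or (B) in the sense of Definition \ref{pmcdef}. Its mean curvature is positive, so two sheets with $\Omega$ between them cannot touch. Hence the metric completion of $\Omega$ is a compact smooth manifold with boundary, and we may assume that $\Omega$ is connected. Alexandrov's reflection method \cite{Al} applies with horizontal hyperplanes. After a vertical translation, it gives
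\[
\Omega=\{(x,z):|z|<u(x)\}.
\]
Here $u\ge0$ is continuous, has compact support, and is smooth on the connected open set $D=\{u>0\}$. Moreover, $\Sigma$ meets $\{z=0\}$ orthogonally.

\subsection{The Height Estimate}
The first step is to show that $\Omega$ has a hole at each channel, and that this hole pulls the graph of $u$ down at a large distance.

\begin{lem}\label{low}
For each $p\in\Gamma$ there is a point of $\bd B_R(p)$ at which $u\le R$.
\end{lem}

\begin{proof}
Suppose that $u>R$ on $\bd B_R(p)$. For $0<a<R$, let $C_a$ be the part in $\{r\le R\}$ of the catenoid about $\{p\}\times\R$ whose waist is $\bd B_a(p)\times\{0\}$. It is minimal in both metrics. On $C_a$ we have
\[
|z|\le a\int_1^{R/a}\frac{dt}{\sqrt{t^{2n-2}-1}}\le a\operatorname{arccosh}(R/a)<R,
\]
so $\bd C_a\subset\Omega$ for all $a$. Also $C_a\subset\Omega$ when $a$ is close to $R$. A minimal hypersurface cannot touch $\Sigma$ from inside $\Omega$. Decreasing $a$, we conclude that $C_a\subset\Omega$ for all $a$. Thus $D\supset B_R(p)\setminus\{p\}$. The set $\Sigma\cap\{z=0\}$ is an immersed manifold of dimension $n-1\ge1$ and has no isolated points. So $p\in D$ as well.

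By (\ref{blowup}), the function $u-w_-$ now has an interior minimum in $B_{r_0}(p)$. The strong maximum principle implies that it is constant. This is impossible, since $u$ is bounded.
\end{proof}

We also need a gradient estimate for a graph which is only defined below some height. The proof is Korevaar's \cite{K}.

\begin{lem}\label{gradient}
Let $v\ge0$ be continuous on $\cl B_1\subset\R^n$. Suppose that near $\{v\le1\}$ it is smooth and its graph has constant mean curvature $H$ with $|H|\le1$. If $v(0)\le\frac12$, then $|Dv(0)|\le C(n)$.
\end{lem}

\begin{proof}
On the graph, the function $\theta=(1+|Dv|^2)^{-1/2}$ satisfies $\Delta\theta=-|A|^2\theta\le0$. Put $\varphi=1-z-|x|^2$ and $\eta=e^{m\varphi}-1$, where $m=4(2n+3)$. The part of the graph where $\varphi\ge0$ is compact, and $\eta/\theta$ has a positive maximum there. At the maximum point $\Delta\eta\le0$, and so
\[
m|\nabla\varphi|^2\le-\Delta\varphi\le2n+3 .
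\]
Thus $|\nabla\varphi|\le\frac12$ at this point. The ambient gradient of $\varphi$ has vertical component $-1$ and length less than $3$, so that $|\nabla\varphi|\ge1-3\theta$. Therefore $\theta\ge\frac16$ at the maximum point, and $\eta/\theta\le6e^m$ wherever $\varphi\ge0$. Since $\varphi\ge\frac12$ above the origin, the lemma follows.
\end{proof}

\begin{prop}\label{height}
If $R$ is large enough, depending only on $n$ and $F_0$, then $u\le2R$ on $\{d\ge R\}$.
\end{prop}

\begin{proof}
In this proof, constants depend only on $n$ and $F_0$. Let $u_*$ be the maximum of $u$ on $\{d\ge R\}$, and suppose $u_*>2R$. About each point of $\Gamma$,
\[
u\le u_*+w_+(r)-w_+(R)\qquad\text{for }r_0<r\le R .
\]
Indeed, otherwise $u-w_+$ would have an interior maximum at a point of $D$, and this is excluded by (\ref{blowup}) and the strong maximum principle. On $[R/2,R]$ we have $|w_+'|\le CR^{1-n}$. It follows that $u\le u_*+C_0$ on $\{d\ge R/2\}$ for some constant $C_0\ge0$.

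Let $G_s=\{y\in\R^n:d(Ry)\ge sR\}$, and define
\[
v(y)=\frac{u_*+C_0-u(Ry)}{R}\ge0\qquad\text{on }G_{1/2}.
\]
Wherever $v<2$ we have $u(Ry)>0$. So on this set $v$ is smooth, and its graph has constant mean curvature of size $R\eps\le2/R$. Applying Lemma \ref{gradient} on balls of radius $\frac14$ gives $|Dv|\le C$ on $G_{3/4}\cap\{v\le\frac18\}$. Hence there is a constant $\delta>0$ such that, if $y\in G_1$ and $v(y)\le\delta$, then $v\le\frac18$ and $|Dv|\le C$ on $B_{2\delta}(y)$. The equation for $v$ is uniformly elliptic on this ball, and the Harnack inequality gives
\begin{equation}\label{harnack}
\sup_{B_\delta(y)}v\le C\big(v(y)+R^{-1}\big).
\end{equation}

There is a point $y_0\in G_1$ with $v(y_0)=C_0/R$. By Lemma \ref{low}, there is a point $y_1$ with $v(y_1)>1$ on the unit sphere about a nearest point of $30n\Z^n$. The set $G_1$ does not depend on $R$, and $y_0$ and $y_1$ are joined in $G_1$ by a path of bounded length. For large $R$, a bounded number of applications of (\ref{harnack}) along this path gives $v(y_1)\le C/R$. This is a contradiction.
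\end{proof}

\subsection{Ruling Out Closed Solutions}
The height estimate lets us slide a barrier through the gaps between the channels.

\begin{prop}\label{confine}
For large $R$, there is a $p\in\Gamma$ such that $\cl D\subset B_{14nR}(p)$.
\end{prop}

\begin{proof}
Put $\varrho(z)=12nR+z^2/(6R)$, and for $y\in\R^n$ define
\[
Q_y=\{(x,z):|z|\le3R,\ |x-y|\le\varrho(z)\}.
\]
Since $|\varrho'|\le1$ and $\varrho''=1/(3R)$, the Euclidean mean curvature of the lateral boundary of $Q_y$ satisfies
\begin{equation}\label{concave}
\frac{1}{\sqrt{1+\varrho'^2}}\left(\frac{n-1}{\varrho}-\frac{\varrho''}{1+\varrho'^2}\right)\le\frac1{\sqrt2}\Big(\frac1{12R}-\frac1{6R}\Big)<-\frac1{20R}.
\end{equation}

Let $Y=\{d\ge14nR\}\subset\R^n$. This is the complement of a union of balls with disjoint closures, so it is connected and unbounded. For $y\in Y$, the body $Q_y$ lies over $\{d>R\}$. There the metric is Euclidean and $\Sigma$ has mean curvature $\eps$. By Proposition \ref{height}, the top and bottom faces of $Q_y$ are disjoint from $\cl\Omega$.

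The set of $y\in Y$ with $Q_y\cap\cl\Omega=\emptyset$ is non-empty and open in $Y$. If $y$ were a point of its relative boundary, then $\Omega$ would lie outside $Q_y$ and $\Sigma$ would touch the lateral boundary of $Q_y$. By (\ref{concave}) this would force $\eps>1/(20R)$, which is false for large $R$. So $Q_y$ is disjoint from $\cl\Omega$ for all $y\in Y$. In particular $\cl D\cap Y=\emptyset$, and the proposition follows because $D$ is connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Use cylindrical coordinates about the line $\{p\}\times\R$ given by Proposition \ref{confine}. Consider the cylinder $r=r_0$ and the vertical translates of the graphs of $w_\pm$. Each is a connected, unbounded solution. If $\Sigma$ touched one of them from one side, with the same normal, then by the strong maximum principle it would contain all of it. This is impossible because $\Sigma$ is compact.

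Suppose $\cl\Omega$ meets $\{r>r_0\}$. By (\ref{blowup}), the function $z-w_+(r)$ attains a maximum on $\cl\Omega\cap\{r>r_0\}$, and the maximum point is such a point of contact. So $\cl\Omega\subset\{r\le r_0\}$. Since $\Sigma$ cannot touch the cylinder, in fact $\cl\Omega\subset\{r<r_0\}$. But then $z-w_-(r)$ attains a maximum on $\cl\Omega$, and this is again such a point of contact. This contradiction shows that (A) and (B) have no solutions.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} A. D. Alexandrov, \emph{A characteristic property of spheres}, Ann. Mat. Pura Appl. 58 (1962).

\bibitem{Ar} V. I. Arnold, \emph{First steps in symplectic topology}, Russian Math. Surveys 41 (1986).

\bibitem{CaMo} L. A. Caffarelli and R. Monneau, \emph{Counter-example in three dimension and homogenization of geometric motions in two dimension}, Arch. Ration. Mech. Anal. 212 (2014).

\bibitem{CM} P. Caldiroli and R. Musina, \emph{Existence of minimal $H$-bubbles}, Commun. Contemp. Math. 4 (2002).

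\bibitem{CZ} C. Conley and E. Zehnder, \emph{The Birkhoff-Lewis fixed point theorem and a conjecture of V. I. Arnold}, Invent. Math. 73 (1983).

\bibitem{Con} G. Contreras, \emph{The Palais-Smale condition on contact type energy levels for convex Lagrangian systems}, Calc. Var. Partial Differential Equations 27 (2006).

\bibitem{Dey} A. Dey, \emph{Existence of multiple closed CMC hypersurfaces with small mean curvature}, J. Differential Geom. 125 (2023).

\bibitem{DCLZZ} A. Dey, G. R. Chambers, Y. Liokumovich, X. Zhou, and J. J. Zhu, \emph{On the existence of PMC hypersurfaces in complete manifolds of finite volume}, arXiv:2611.31623.

\bibitem{GN} M. Goldman and M. Novaga, \emph{Volume-constrained minimizers for the prescribed curvature problem in periodic media}, Calc. Var. Partial Differential Equations 44 (2012).

\bibitem{HK} E. Heintze and H. Karcher, \emph{A general comparison theorem with applications to volume estimates for submanifolds}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).

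\bibitem{K} N. Korevaar, \emph{An easy proof of the interior gradient bound for solutions to the prescribed mean curvature equation}, Proc. Sympos. Pure Math. 45, Part 2 (1986).

\bibitem{MNS} F. C. Marques, A. Neves, and A. Song, \emph{Equidistribution of minimal hypersurfaces for generic metrics}, Invent. Math. 216 (2019).

\bibitem{Maz} L. Mazurowski, \emph{Prescribed mean curvature min-max theory in some non-compact manifolds}, Adv. Math. (2025), arXiv:2204.07493.

\bibitem{MZ} L. Mazurowski and J. Zhu, \emph{Existence of constant mean curvature surfaces in asymptotically flat and asymptotically hyperbolic manifolds}, arXiv:2502.18455.

\bibitem{MMPR} W. H. Meeks III, P. Mira, J. P\'erez, and A. Ros, \emph{Constant mean curvature spheres in homogeneous three-manifolds}, Invent. Math. 224 (2021).

\bibitem{Struwe} M. Struwe, \emph{The existence of surfaces of constant mean curvature with free boundaries}, Acta Math. 160 (1988).

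\bibitem{Stryker} D. Stryker, \emph{Min-max construction of prescribed mean curvature hypersurfaces in noncompact manifolds}, arXiv:2409.07330.

\bibitem{TW} A. Treibergs and S. W. Wei, \emph{Embedded hyperspheres with prescribed mean curvature}, J. Differential Geom. 18 (1983).

\bibitem{Y} S.-T. Yau, \emph{Problem section}, Seminar on Differential Geometry, Ann. of Math. Stud. 102, Princeton Univ. Press, 1982.

\bibitem{Z} X. Zhou, \emph{On the Multiplicity One Conjecture in min-max theory}, Ann. of Math. 192 (2020), arXiv:1901.01173.

\bibitem{ZZ} X. Zhou and J. J. Zhu, \emph{Existence of hypersurfaces with prescribed mean curvature I: generic min-max}, Camb. J. Math. 8 (2020).

\end{thebibliography}

\end{document}
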